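\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\q{\mathfrak q}\def\h{\mathfrak h}
\def\fk{\mathfrak k}\def\fj{\mathfrak j}\def\fl{\mathfrak l}\def\fd{\mathfrak d}
\def\La{\Lambda}\def\w{\mathbf w}\def\wh{\widehat}
\def\cH{\mathcal H}\def\cC{\mathcal C}\def\cT{\mathcal T}
\def\cF{\mathcal F}\def\cE{\mathcal E}
\DeclareMathOperator{\sz}{sz}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\sgn}{sgn}
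\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Weil representations and endoscopic transfer\\ in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group with compact centre over a finite extension of $\mathbb Q_p$, with $p$ arbitrary. Let $M$ be an elliptic twisted Levi subgroup, possibly wildly ramified. A Weil representation of $M$, twisted by a sufficiently regular character, carries discrete series of $M$ to discrete series of $G$. We prove that this map commutes with endoscopic transfer. The existence of discrete $L$-packets satisfying stability, the character identities and the formal degree formula is thereby reduced to finitely many parameters. For symplectic groups, $p=2$ included, we obtain the reducibility set of every cuspidal representation from a finite table.

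\noindent\textit{Mathematics Subject Classification:} 22E50
\end{abstract}

\section*{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, and let $\sigma$ be an irreducible cuspidal representation of a symplectic group over $F$. Write $\Red(\sigma)$ for the set of pairs $(\pi,s)$, with $\pi$ a self-dual cuspidal representation of some $\GL_n(F)$ and $s\ge1$ real, such that $\pi|\det|^s\otimes\sigma$ induces reducibly. M\oe glin showed that this finite set determines the $L$-packet of $\sigma$. Blondel \cite{Bl} set out to compute it from a type of $\sigma$. Her main step uses a finite Weil representation to compare a classical group with a subgroup of the same rank. For odd $p$ this programme was carried out, up to unramified twists, in \cite{BHS}; see also \cite{Ta} for epipelagic representations.

Behind it lies a question about every reductive group. Given a construction of representations, which of them form an $L$-packet, and do these packets satisfy the identities of endoscopy? For general groups the known answers assume tame ramification. Yu's types \cite{Yu} reduce Hecke algebras to depth zero \cite{AFMO}. Packets of regular and non-singular supercuspidal representations have been constructed, and character identities for them have been proved when $p$ is large \cite{DR,Ka1,FKS}. Fintzen and Kaletha \cite{FK} explain the signs in that theory by a Weil representation of a double cover, for tame groups and odd $p$. Recent preprints \cite{P1,P2}, which are not used here, construct supercuspidal representations and types with no hypothesis on $p$.

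We study packets with no hypothesis on $p$ or on ramification. Let $M$ be a twisted Levi subgroup of $G$, and let $\chi$ be a character of $M$ whose differential $X$ is large on every coroot outside $M$. The form $X([u,u'])$ on $\g/\m$ gives a Weil representation of $M$. It plays the part of a $\beta$-extension and defines a map $R$ from representations of $M$ to representations of $G$. Suppose that $G$ has compact centre. The results are as follows.
\begin{enumerate}
\item \emph{The map $R$ commutes with endoscopic transfer of elliptic characters} (Theorem \ref{main}). This is the main result. It is unconditional, and neither $M$ nor the representation of $M$ is assumed to be toral or tame.
\item The map $R$ carries packets to packets, together with stability, the character identities and the formal degree formula of \cite{HII} (Theorem \ref{packets}). For given $G$ and $F$, the existence of such a packet for every discrete parameter therefore follows from its existence for finitely many (Corollary \ref{finite}).
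\item For a symplectic group, $\Red(R\tau)$ is given by an exact formula in terms of $\tau$, with no ambiguity of unramified twist. Finitely many $\tau$ account for all cuspidal representations (Theorem \ref{red}).
\end{enumerate}

This is not a proof of the local Langlands conjecture. The finite sets in (ii) and (iii) are neither treated nor listed. Our character identities hold up to a scalar of absolute value one, so we do not single out a generic member. We do not show that parameters and packets correspond bijectively. We consider only endoscopic data that admit an $L$-embedding, as all do when the derived group is simply connected.

The paper has three parts. The first is preparatory. It constructs $R$ by a Hecke algebra isomorphism and shows that $R$ reaches every representation. The ideas go back to Howe \cite{H}, Howe--Moy \cite{HM} and Duflo \cite{D}, and the use of finite generation imitates Kazhdan \cite{Kz2}.

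The second part proves the transfer theorem. As in \cite{DR,Ka1}, we use descent and Waldspurger's theorem on Fourier transforms. We avoid computing the constants of descent, by an argument modelled on Harish-Chandra's uniqueness theorem for real discrete series. Both sides of the identity are shown to depend on $\chi$ in a rigid way. It is then enough to compare them at one regular element at a time, as $X$ tends to infinity.

The third part contains the applications.

\section*{Notations}

We write $\mathfrak o$, $\varpi$, $q$, $v$ for the integers, a uniformizer, the residual cardinality and the valuation of $F$. The Galois and Weil groups are $\Gamma$ and $W_F$. The additive character $\psi$ is trivial on $\mathfrak o$ and not on $\varpi^{-1}\mathfrak o$. A connected reductive group and its group of $F$-points are denoted by the same letter. The connected centralizer of $s$ is $G_s$, and $e(G)$ is the Kottwitz sign. The Hecke algebra $\cH(G)$ consists of measures; $\delta_g$ is a Dirac measure and $e_K$ the Haar probability measure of $K$.

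We fix a non-degenerate invariant symmetric form $\langle\,,\rangle$ on $\g$. It is restricted to subgroups of maximal rank and transferred to inner forms and endoscopic groups. We write $gY$ for $\mathrm{Ad}(g)Y$. If $\fl$ is a lattice in a non-degenerate subspace, $\fl^\perp$ is its dual in that subspace.

Fix a faithful representation of $G$, and let $\val(Y)$ be the least valuation of an eigenvalue of $Y$. A lattice $\fl$ in a Lie subalgebra is \emph{uniform} if $[\fl,\fl]\subset p^5\fl$ and $\fl$ maps some lattice of the representation into $p^2$ times itself. Then $\exp\fl$ is a group. Its law is the Campbell--Hausdorff series, whose term of degree $k$ has coefficients in $p^{1-k}\mathbb Z_p$. The exponential is injective on the union of all u\-ni\-form lattices. By \emph{Hensel's lemma} we mean that a self-map of a lattice which is the identity plus a contraction is a measure-preserving bijection.

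A \emph{datum} $(G,M,\nu)$ consists of a twisted Levi subgroup $M$ and a homomorphism $\nu$ from $M$ to a torus $D$. We require that a root $\alpha$ of $G$, for a maximal torus of $M$, be a root of $M$ exactly when $\nu\circ\alpha^\vee$ is trivial. The basic case is $D=M/M_{\rm der}$. The other roots are called \emph{outer}. We write $\g=\m\oplus\q$ for the orthogonal decomposition, and use the following objects.
\begin{itemize}
\item The \emph{ray} of an outer root $\alpha$ is $r=\mathbb Q_{>0}\,(\nu\circ\alpha^\vee)$. The root spaces with ray $r$ span an $M$-module $\q_r$, defined over the field of definition $F_r$ of $r$. The ray is \emph{symmetric} if $-r\in\Gamma r$; then $F_r/F_{\pm r}$ is quadratic, with character $\sgn_r$.

\item We fix $\Gamma$-equivariant characters $\zeta_r$ of $F_r^\times$, extending $\sgn_r$ for symmetric $r$ and trivial otherwise. The characters $\zeta_\alpha=\zeta_r\circ N_{F_\alpha/F_r}$ are $\chi$-data \cite{LS1} for the outer roots of any maximal torus of $M$. For $m\in M$ with $\det(m-1\mid\q)\ne0$ put
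\[
\Xi(m)=\prod_{r\bmod\Gamma}\zeta_r\big(\det(m-1\mid\q_r)\big).
\]
On a maximal torus this equals $\prod_\alpha\zeta_\alpha(\alpha(m)-1)$, over the outer roots modulo $\Gamma$.

\item An element $X\in\fd^*$ is viewed as a central element of $\m$. Let $X_\alpha$ be its value on the coroot of $\alpha$. It is \emph{regular} if $X_\alpha\neq0$ for all outer $\alpha$. Its \emph{size} is $\sz(X)=\min(-v(X_\alpha))$, taken over these roots.

\item A regular $X$ is in the \emph{class} of $X^0$ if $X^0_\alpha=c_r^2X_\alpha$ for a $\Gamma$-equivariant family $c_r=c_{-r}$, where $r$ is the ray of $\alpha$. There are finitely many classes. We treat one at a time and choose such a family for each $X$. It defines an automorphism $c$ of $\q$ commuting with $M$.

\item Fix a small lattice $\fd_0\subset\fd$. The letter $x$ denotes a pair $(X,\chi)$, with $X$ in the class and $\chi$ a unitary character of $D(F)$ such that $\chi(\exp Y)=\psi(X(Y))$ on $\fd_0$. Every $X$ has such a $\chi$. We also write $\chi$ for $\chi\circ\nu$. The words \emph{for $x$ large} mean: whenever $\sz(X)$ exceeds a constant.
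\end{itemize}

\section{A Weil representation and the map $R$}

\subsection{Essential facts}

The form $B(u,u')=\langle X^0,[u,u']\rangle$ on $\q$ is symplectic and $M$-invariant, and $\langle X,[cu,cu']\rangle=B(u,u')$. Let $S$ be its smooth Heisenberg representation, so that
\[
\w(u)\w(u')=\psi(\tfrac12B(u,u'))\,\w(u+u').
\]
Integration against $\w$ identifies $C_c^\infty(\q)$ with the smooth operators of finite rank. Let $\La^\sharp$ be the $B$-dual of a lattice $\La$. If $\La\subset2\La^\sharp$, the average $P_\La$ of $\w$ over $\La$ is a projector. Its image $S^\La$ is irreducible under $\w(\La^\sharp)$ and has dimension $[\La^\sharp:\La]^{1/2}$.

Suppose that a unitary operator $A$ implements $g\in\Sp(\q)$, with $\det(g-1)\ne0$. Then $\tr(AP_\La)$ is independent of $\La$ for $\La$ small, and has absolute value $|\det(g-1)|^{-1/2}$ (see \cite{Th}). We call it $\tr A$.

\begin{Lemma}\label{weil}
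There is a smooth unitary representation $\omega_0$ of $M$ on $S$, trivial on the centre of $G$, with $\omega_0(m)\w(u)\omega_0(m)^{-1}=\w(mu)$ and
\[
\tr\omega_0(m)=b_M\,\Xi(m)\,|\det(m-1\mid\q)|^{-1/2},\qquad |b_M|=1 .
\]
If $G$ and $M$ are quasi-split and $y\in Z^1(F,M)$, then $b_{M_y}=e(G_y)e(M_y)\,b_M$.
\end{Lemma}

\begin{proof}
We take a tensor product over the orbits of $\pm\Gamma$ on rays. A non-symmetric orbit contributes two $M$-stable Lagrangians. We let $M$ act unitarily on the functions on one of them, and the trace is positive.

A symmetric orbit contributes a skew-Hermitian $F_r$-space $V=\q_r$, on which $M$ acts through $U(V)$. The operators of finite rank form the Schr\"odinger model of $V\oplus(-V)$ attached to the diagonal, and the trace is evaluation at $0$. Kudla \cite[Theorem 3.1]{Ku} attaches to $\zeta_r$ a representation of $U(V\oplus(-V))$ on this model. An element $a$ of the Siegel Levi subgroup acts by a substitution times $\zeta_r(\det a)|\det a|^{1/2}$. The unipotent radical acts by characters of second degree, and the Weyl element by a multiple of the Fourier transform.

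The subgroup $U(V)\times1$ acts by left multiplication by a representation, which we take as $\omega_0$. For the diagonal and antidiagonal, the off-diagonal blocks of $(g,1)$ are $(g-1)/2$. The Bruhat decomposition therefore gives
\[
\tr\omega_0(g)=b\;\zeta_r\big(\disc(V)\det(g-1)\big)^{\pm1}\,|\det(g-1)|^{-1/2},
\]
where $b$ depends on $V$ only through its dimension. The sign depends only on conventions. We make it $+$ by using $\zeta_r^{-1}$ in the construction if necessary.

Twisting by $y$ thus multiplies $b_M$ by $\prod_r\sgn_r(\disc\q_{r,y}/\disc\q_r)$. On $\q_r$ the quadratic form $\langle u,u\rangle$ is the trace of a Hermitian form, whose discriminant changes in the same way. So this product is the ratio of the Weil indices of $\q_y$ and $\q$. The corresponding ratios for $\g$ and $\m$ are $e(G_y)$ and $e(M_y)$. This is proved in \cite{G} for the Killing form. Rescaling the form on simple factors does not change the ratios, because inner twisting preserves discriminants.
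\end{proof}

We put $\omega=\chi\,\omega_0$.

\subsection{An isomorphism of Hecke algebras}

A \emph{frame} is a pair of lattices $\fk\subset\m$, $\La\subset\q$ such that $\fk$ is uniform, $d\nu(\fk)\subset\fd_0$,
\[
\La\subset2\La^\sharp,\qquad[\fk,\La^\sharp]\subset p^5\La,
\]
and $\omega_0(\exp\fk)$ is trivial on $S^\La$. Any pair becomes a frame on multiplying $\La$, and then $\fk$, by a high power of $p$. Put $\fk_n=\varpi^n\fk$ and $K_n=\exp\fk_n$. An irreducible representation of $M$ has \emph{level at most $n$} if it has a non-zero $K_n$-fixed vector.

The frame is \emph{good} if there is a compact set $\Sigma\subset M$ whose double cosets generate $\cH(M,K_n)$ for every $n\ge0$. This holds when $\fk$ is a Moy--Prasad lattice at a special vertex. Indeed $K_n$ is then normal in a special maximal compact subgroup and has an Iwahori decomposition. By the Cartan decomposition, that subgroup and finitely many dominant elements will serve as $\Sigma$.

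Below, $O(1)$ is independent of $n$ and $X$.

\begin{Lemma}\label{estimates}
Given lattices $\fk\subset\m$ and $\La_1,\La_2\subset\q$, there is $C$ such that the following hold whenever $n\ge0$ and $\sz(X)\ge n+C$.
\begin{enumerate}
\item $[c\La_1,c\La_1]\subset\varpi^n\fk\oplus c\La_2$.
\item Let $g\in G(\bar F)$ and $Y,Y'\in\m(\bar F)$, with $\val(Y),\val(Y')\ge-n$. If $g(X+Y)=X+Y'$, then $g\in M(\bar F)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Work with root vectors over a splitting field. On $\g_\alpha$ the operator $c$ is a scalar $c_\alpha$, of valuation $-v(X_\alpha)/2+O(1)$. This settles the component in $\m$. If $\gamma=\alpha+\beta$ is outer, $X_\gamma$ is a fixed rational combination of $X_\alpha$ and $X_\beta$. Hence $v(c_\gamma)\le\max(v(c_\alpha),v(c_\beta))+O(1)$, and $v(c_\alpha c_\beta/c_\gamma)\ge\sz(X)/2-O(1)$.

(ii) Take semisimple parts and conjugate them by $M(\bar F)$ into one Cartan subalgebra. Some $w$ in the Weyl group then sends $X+Y$ to $X+Y'$. The average of $X$ under the powers of $w$ differs from $X$ by an element of valuation at least $-n-O(1)$, so no outer root vanishes on it. Its stabilizer is generated by reflections, so $w$ lies in the Weyl group of $M$. Finally, the centralizer of $X+Y$ is connected and has no outer root.
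\end{proof}

Fix a frame, and let $\sz(X)\ge n+C$ with $C$ large. Put $K=K_n$, $\fj=\fk_n\oplus c\La$ and $\fj^\sharp=\fk_n\oplus c\La^\sharp$. These two lattices are uniform; let $J\subset J^\sharp$ be their exponentials. By Lemma \ref{estimates} and duality,
\begin{equation}\label{brackets}
[\fj^\sharp,\fj^\sharp]\subset p^5\fj,\qquad
[\fj^\sharp,\fj^\perp]\subset p^5\fj^\perp,\qquad
\fj^\perp=\fk_n^\perp\oplus[c\La^\sharp,X].
\end{equation}
For $a,a'\in\fj^\sharp$, the element $\log(\exp a\exp a')$ is congruent to $a+a'$ modulo $p\fj$. Its pairing with $X$ is congruent to $\langle X,a+a'+\frac12[a,a']\rangle$ modulo $\mathfrak o$. Hence
\[
\eta(\exp a)=\psi(\langle X,a\rangle)\,\w(c^{-1}a_\q)
\]
is an irreducible representation of $J^\sharp$ on $S^\La$. On $J$ it is a multiple of the character $\theta_X(\exp a)=\psi(\langle X,a\rangle)$. Let $e\in\cH(G)$ be the idempotent of $\theta_X$. Comparing dimensions, $\eta$ identifies $e\cH(J^\sharp)$ with $\End(S^\La)$.

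\begin{Lemma}\label{intertwining}
\begin{enumerate}
\item Every element of $X+\fj^\perp$ is conjugate under $J^\sharp$ to an element of $X+\fk_n^\perp$.
\item The intertwining of $\theta_X$ is contained in $J^\sharp MJ^\sharp$.
\item For $m\in M$ we have $J^\sharp mJ^\sharp\cap M=KmK$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), apply Hensel's lemma to $(u,Y)\mapsto\exp(\ad u)(X+Y)$ on $c\La^\sharp\times\fk_n^\perp$, using (\ref{brackets}). If $g$ intertwines $\theta_X$, then $X+\fj^\perp$ meets $g(X+\fj^\perp)$. So (ii) follows from (i) and Lemma \ref{estimates}.

For (iii), note that $J^\sharp=\exp(c\La^\sharp)K$. It is therefore enough to show that $u\mapsto\exp(\ad u)X$ is injective on the union of the $M$-conjugates of $c\La^\sharp$. Consider the $M$-equivariant power series
\[
u\longmapsto(\ad X)^{-1}\big(X-\exp(\ad u)X\big)_\q .
\]
On each of these lattices it is $u$ plus higher terms whose coefficients lie in $p\mathfrak o$ and tend to $0$. So its formal inverse converges on each of them. That inverse does not depend on the lattice, and it recovers $u$.
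\end{proof}

Two characters occurring in one irreducible representation intertwine. So (i) has the following consequence.
\begin{equation}\label{close}
\parbox{0.85\textwidth}{If an irreducible representation contains $\theta_X$, and also $\theta_{X'}$ for a second datum, frame and level $n'$, then $X+\fk_n^\perp$ and $X'+\fk_{n'}'^{\perp}$ contain conjugate elements.}
\end{equation}

\begin{Proposition}\label{hecke}
For a good frame there is $C$ such that, whenever $\sz(X)\ge n+C$, the formula
\[
\Psi(e\,\delta_{jmj'}\,e)=e_K\delta_me_K\otimes\eta(j)\,P_\La\omega(m)P_\La\,\eta(j')
\qquad(j,j'\in J^\sharp,\ m\in M)
\]
defines an isomorphism of $*$-algebras $e\cH(G)e\to\cH(M,K)\otimes\End(S^\La)$.
\end{Proposition}

\begin{proof}
We first show that $\Psi$ is a linear bijection, for any frame. By Lemma \ref{intertwining} we may treat one double coset. Put $J_m=J^\sharp\cap mJ^\sharp m^{-1}=\exp(\fj^\sharp\cap m\fj^\sharp)$. The part of $e\cH(G)e$ supported on $J^\sharp mJ^\sharp$ is $\End(S^\La)\otimes_{J_m}\End(S^\La)$. The operator $P_\La\omega(m)P_\La$ intertwines the two actions of $J_m$, so $\Psi$ is well defined.

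This operator is non-zero, since the function on $\q$ corresponding to $P_\La P_{m\La}$ is positive at $0$. Hence $\Psi$ is onto.

For injectivity we need the space of intertwining operators to be a line. An operator $S^{m\La}\to S^\La$ commuting with $\w(\La^\sharp\cap m\La^\sharp)$ corresponds to a function supported in $\La+m\La$. It is therefore a multiple of $P_\La P_{m\La}$.

We turn to multiplicativity. Consider words in the letters $m\in M$ and $\exp(cu)$, $u\in\q$. Give these letters the \emph{symbols} $\delta_m\otimes\omega(m)$ and $\delta_1\otimes\w(u)$, and let $[w]$ be the product of the symbols in a word $w$. The rule $m\exp(cu)=\exp(c\,mu)\,m$ changes neither the value of a word in $G$ nor its symbol.

Let $(\fk^\circ,\La^\circ)$ be a frame contained in $(\fk,\La)$, with objects $e^\circ,K^\circ,\Psi^\circ$ at level $n$. Suppose that the letters of $w$ lying in $M$ can be collected at one place so that all other letters lie in $\exp(c\La^{\circ\sharp})$. Then, by definition,
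\begin{equation}\label{words}
\Psi^\circ(e^\circ\delta_we^\circ)=(e_{K^\circ}\otimes P_{\La^\circ})\,[w]\,(e_{K^\circ}\otimes P_{\La^\circ}).
\end{equation}
Now $e$ is the average of $\chi(k)^{-1}\delta_{\exp(cu)k}$ over $u\in\La$ and $k\in K$. The corresponding average of symbols is $e_K\otimes P_\La$. So (\ref{words}) shows that $\Psi^\circ$ extends $\Psi$.

Let $a=e\delta_{jm'j'}e$ with $j,j'\in\exp(c\La^\sharp)$ and $m'\in M$, and let $m\in\Sigma$. Expand $a\delta_me$ as an average of words, and collect the letters from $M$ at the place of $m'$. The other letters are conjugated only by elements of a compact set, independent of $m'$, $n$ and $X$. So (\ref{words}) applies if $\La^\circ$ was chosen small enough. It gives $\Psi(a\cdot e\delta_me)=\Psi(a)\Psi(e\delta_me)$.

The elements $a'$ with $\Psi(aa')=\Psi(a)\Psi(a')$ for all $a$ form a subalgebra. Its image is a subalgebra containing $e_K\otimes\End(S^\La)$ and the $\Psi(e\delta_me)$, $m\in\Sigma$. These generate the target. Compatibility with $*$ is clear from the formula.
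\end{proof}

We obtain a bijection $R=R_x$ from the irreducible $\tau$ of level at most $n$ to the irreducible $\pi$ with $e\pi\ne0$. It is defined by
\[
e\,R\tau\simeq\tau^K\otimes S^\La .
\]
Since $\Psi^\circ$ extends $\Psi$, two frames give the same map once $\sz(X)-n$ exceeds a constant. If $M=G$ then $R\tau=\tau\otimes\chi$.

Give $\q$ the self-dual measure for $\langle X,[u,u']\rangle$, and give $\g$ its product with the measure of $\m$. Then $\vol(J)\dim S^\La=\vol(K)$. So $\Psi$ carries evaluation at $1$ to evaluation at $1$ tensored with the trace. By \cite{BHK}, such a $*$-isomorphism matches tempered representations and Plancherel measures. In particular, suppose that $G$ has compact centre. Then $R\tau$ is in the discrete series exactly when $M$ has compact centre and $\tau$ is in the discrete series, and their formal degrees agree.

\subsection{Exhaustion}

Fix representatives $M$ of the finitely many conjugacy classes of twisted Levi subgroups, with $D=M/M_{\rm der}$. Fix a good frame for each class of regular elements.

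\begin{Proposition}\label{exhaustion}
For every function $N:\mathbb N\to\mathbb N$ there is $n_0$ with the following property. Every irreducible representation of $G$ is $R_x\tau$ for one of these $M$, where $\tau$ has level at most $n$, $n\le n_0$ and $\sz(X)\ge N(n)$.
\end{Proposition}

\begin{proof}
A change of frames shifts levels by a bounded amount, so the statement does not depend on the frames.

\emph{First step.} Let $C_1$ be given. We show that an irreducible $\pi$ either has a twist of level bounded in terms of $C_1$, or is $R_x\tau_1$ with $M\ne G$, $\tau_1$ of level at most $n$ and $\sz(X)\ge n+C_1$, for some $n$.

Let $L_i=\exp\varpi^i\fl$ define the level on $G$. Twisting only adds a central element to $X$, so we assume that the level $\ell$ of $\pi$ is least among its twists. The group $L_{\lceil\ell/2\rceil}/L_\ell$ is abelian. Hence $\pi$ contains a character $\exp a\mapsto\psi(\langle\varpi^{-\ell}Z_\pi,a\rangle)$ of $L_{\lceil\ell/2\rceil}$, with $Z_\pi\in\fl^\perp$.

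For $Z\in\fl^\perp$, let $X_Z$ be a conjugate of its semisimple part whose centralizer $M$ is on our list. Put $X=\varpi^{-\ell}X_Z$. The class of $X$ depends only on the parity of $\ell$, which we fix. Choose, in this order and independently of $\ell$:
\begin{itemize}
\item $b\ge0$ with $X_Z\in\varpi^{-b}\fl^\perp$, and put $k=\lceil(\ell+b)/2\rceil$;
\item a good frame with $c\La\subset\varpi^k\fl$;
\item $d$ so that $\sz(X_Z)+d$ exceeds $C_1$ by the constant needed to compare this frame with the fixed one;
\item $d'\ge1$ with $X_Z+\varpi^{d'}\fl^\perp\subset L_0\cdot(X_Z+\varpi^d\fk^\perp)$, which is possible because $L_0\times\m\to\g$ is submersive at $(1,X_Z)$;
\item $g\in G$ with $gZ\in X_Z+\varpi^{d'}\fl^\perp$, which is possible by the Jacobson--Morozov theorem.
\end{itemize}
The last condition holds on a neighbourhood of $Z$, and finitely many such neighbourhoods cover $\fl^\perp$. Use one that contains $Z_\pi$.

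For $\ell$ large, $\pi$ then contains the character of $L_{\ell-d'}$ defined by $X$. By minimality of $\ell$ we have $M\ne G$. Since $L_k/L_{\ell+b}$ is abelian, $\pi$ contains a character of $L_k$ defined by some $Z'\in X+\varpi^{d'-\ell}\fl^\perp$. After conjugation by $L_0$ we have $Z'\in X+\fk_{\ell-d}^\perp$. This character restricts to $\theta_X$ on $\exp(\fk_{\ell-d}\oplus c\La)$, as required.

\emph{Second step.} We use induction on $\dim G$. Let $\pi=R_x\tau_1$ as above. Then $\tau_1$ contains a character $\theta_{X'}$ of a group $J'\subset M$, attached to some $M'\subset M$ at a bounded level $n'$. We may prescribe any lower bound for $\sz(X')$ in terms of $n'$, and we may assume $J'\subset\exp\fk$. The constant $C_1$ is chosen after these bounds.

By (\ref{close}), applied in $M$, we have $\val(X')\ge-\max(n,n')-O(1)$. So after increasing $n$ by a bounded amount, $K_n$ lies in $J'$ and in the kernel of $\theta_{X'}$. Put $X''=X+X'$. For roots of $M$ we have $X''_\alpha=X'_\alpha$. For the other roots $v(X''_\alpha)=v(X_\alpha)$, if $C_1$ is large. Thus $X''$ has size $\min(\sz X,\sz X')$ for $(G,M')$.

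The group $J'$ acts on $e\pi=\tau_1^{K_n}\otimes S^\La$ through $\tau_1\otimes\chi$. So $\pi$ has a non-zero vector fixed by $\exp(c\La)$ on which $J'$ acts by the character defined by $X''$.

The eigenvalues of $c''$ have the valuations of those of $c'$ on $\m$, and of $c$ on $\q$, up to $O(1)$. Take a fixed small frame $(\fk'',\La'')$ for $(G,M')$, with $\La''$ the sum of its intersections with $\m$ and $\q$. The exponentials of $\fk''_{n'}$ and $c''(\La''\cap\m)$ lie in $J'$, and $c''(\La''\cap\q)\subset c\La$. These three pieces generate $J''$. Hence $\pi$ contains $\theta_{X''}$ at level $n'$.
\end{proof}

\section{Endoscopic transfer}

In this part all groups, including the subgroups $M$ of data, have compact centre. An element is \emph{elliptic} if it lies in a compact maximal torus, or in the Lie algebra of one.

\subsection{Facts from harmonic analysis}\label{facts}

Orbital integrals and characters are normalized by the square root of the absolute value of the Weyl discriminant. Compact tori have volume $1$. A test function is \emph{cuspidal} if its non-elliptic regular orbital integrals vanish. Let $\cC(G)$ and $\cC(\g)$ be the spaces of orbital integrals of cuspidal functions. Their elements are functions on the strongly regular elliptic set. The Fourier transform $\cF$, with kernel $\psi(-\langle Z,Y\rangle)$ and self-dual measure, acts on $\cC(\g)$. We use the following known results.

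\smallskip\noindent\textbf{(A)} \cite{Kz1} Two test functions have the same orbital integrals exactly when they have the same traces. The orbital integrals of a pseudo-coefficient of a discrete series representation $\pi$ are $\overline{\Theta_\pi}$ on the elliptic set and $0$ elsewhere. Thus $\Theta_\pi\in\cC(G)$.

\smallskip\noindent\textbf{(B)} (Harish-Chandra descent; see \cite[I.4]{MW}.) Let $s$ be elliptic, and let $h\in\cC(\g_s)$ be supported near $0$. Put $(\cE_sh)(\gamma)=\sum h(Y)$, over the $G_s$-classes of $Y$ with $s\exp Y$ conjugate to $\gamma$. Then $\cE_sh\in\cC(G)$. If $h$ comes from $f$, the image of $f(Y)\,dY$ under $Y\mapsto s\exp Y$ has orbital integrals $|\det(1-s\mid\g/\g_s)|^{-1/2}\cE_sh$. Every element of $\cC(G)$ is a finite sum of terms $\cE_sh$, with supports in neighbourhoods prescribed for each $s$.

\smallskip\noindent\textbf{(C)} Let $H$ be an inner form of an endoscopic group of $G$, and $\Delta$ a transfer factor \cite{LS1} without the term $\Delta_{IV}$. Put
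\[
(\cT\phi)(\gamma)=|H^1(F,G_\gamma)|^{-1}\sum_{\gamma'}\Delta(\gamma',\gamma)\,\phi(\gamma'),
\]
where $\gamma'$ runs over conjugacy classes in $H$. Define $\cT$ in the same way for Lie algebras. Up to a constant and complex conjugation, $\cT$ is the stable orbital integral followed by the adjoint of the transfer of cuspidal functions. It maps $\cC(H)$ to $\cC(G)$ and $\cC(\h)$ to $\cC(\g)$. On Lie algebras it commutes with $\cF$ up to a constant. See \cite{W}, \cite[\S3]{A} and \cite[I.4]{MW}; these results are unconditional by \cite{N}.

\smallskip\noindent\textbf{(D)} \cite{LS2,W} Near a pair of corresponding semisimple elements, of the groups or of the Lie algebras, the transfer factor is a constant times the Lie algebra factor of their connected centralizers. Consequently, for $s\in G$ elliptic there are finitely many elliptic $s_i\in H$ corresponding to $s$, and constants $b_i$, such that
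\[
(\cT\phi)(s\exp Y)=\sum_ib_i\,\cT_i\big(\phi(s_i\exp\,\cdot\,)\big)(Y).
\]
Here $\cT_i$ is the operator for $(\h_{s_i},\g_s)$, and $Y$ lies in a neighbourhood of $0$ independent of $\phi$. On a fixed pair of Cartan subalgebras, the Lie algebra factor is a constant times $\prod\sgn_\alpha(\alpha(Y)/a_\alpha)$. The $a_\alpha$ are $a$-data, and the product is over the symmetric orbits of roots not from $H$.

\subsection{The local form of $R$}

For $f\in\cH(M,K)$ put $f^G=\Psi^{-1}(f\otimes P_\La)/\dim S^\La$. Its trace on $R\tau$ is $\tr\tau(f)$, and its trace on any other irreducible representation is $0$. If $\bar h$ is the orbital integral of $f$, let $\overline{R_xh}$ be that of $f^G$. By (A), any two choices of $f$ and of the frame give the same $R_xh$ for $x$ large. Pseudo-coefficients go to pseudo-coefficients, so
\[
R_x\Theta_\tau=\Theta_{R_x\tau}\qquad\text{for $\tau$ in the discrete series.}
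\]

We now define the analogue of $R_x$ for Lie algebras. For $\phi\in\cC(\m)$ put $(A_X\phi)(Z')=\sum\phi(Z)$, over the $M$-classes of $Z$ with $X+Z$ conjugate to $Z'$. Put
\[
\Ind_X=\cF^{-1}A_X\,\cF .
\]

\begin{Lemma}\label{lie}
Let $h\in\cC(\m)$ come from a function $f$ supported in a lattice $\fk_*$. Let $\La\subset\q$ be a lattice with $[\fk_*,\La^\sharp]\subset p^5\La$. For $X$ large, the function
\[
f_X(Y)=f(Y_\m)\,\psi(\langle X,Y\rangle)\,\mathbf 1_{c\La}(Y_\q)/\vol(c\La)
\]
is cuspidal, with orbital integrals $b_\La\Ind_Xh$. The constant $b_\La>0$ is independent of $X$ and $f$.
\end{Lemma}

\begin{proof}
Let $f$ be invariant under a lattice $\fk\subset\fk_*$. Put $\fj=\fk\oplus c\La$ and $\fj_*=\fk_*\oplus c\La$. The function $\cF f_X$ is supported in $X+\fj^\perp$ and invariant under $\fj_*^\perp$. On its support it is $Z\mapsto\cF f(Z_\m-X)$.

For $X$ large we have $[c\La^\sharp,\fj_*]\subset p^5\fj$, hence $[c\La^\sharp,\fj^\perp]\subset p^5\fj_*^\perp$. So $(u,Z)\mapsto\exp(\ad u)(X+Z)$ is a bijection $c\La^\sharp\times\fk^\perp\to X+\fj^\perp$ preserving probability measures. It pulls $\cF f_X$ back to $\cF f(Z)$. The Weyl integration formula now shows that $\cF f_X$ is cuspidal, with orbital integrals
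\[
\vol(c\La^\sharp)\,|\det(\ad X\mid\q)|^{1/2}\,A_X\cF h .
\]
The constant is independent of $X$ because $c^2\ad X=\ad X^0$ on $\q$.
\end{proof}

Any large enough $\La$ satisfies the hypothesis, and $c\La$ shrinks to $0$ as $X$ grows. So $\Ind_X$ is local:
\begin{equation}\label{local}
\parbox{0.85\textwidth}{if $U\subset\g$ is open, closed and invariant, and $h$ vanishes on $U\cap\m$, then $\Ind_Xh$ vanishes on $U$ for $X$ large.}
\end{equation}

\begin{Proposition}\label{localform}
Let $s\in M$ be elliptic. There is $b(s)\neq0$ such that, for every $h\in\cC(\m_s)$ with small enough support and for $x$ large,
\[
R_x(\cE_sh)=b(s)\,\chi(s)\,\cE_s(\Ind_Xh).
\]
Here $\Ind_X$ refers to the datum $(G_s,M_s,\nu)$. If $s$ is regular in $G$, then $b(s)=b_M\Xi(s)$.
\end{Proposition}

\begin{proof}
Choose $s$-stable lattices $\fk_*\subset\m$ and $\La\subset\q$ that are the sums of their intersections with the kernel and the image of $s-1$. We mark these parts by a lower and an upper $s$. Choose $a\ge0$ such that $(s-1)^{-1}$ maps the image parts into $p^{-a}$ times themselves. Multiply $\La$, and then $\fk_*$, by powers of $p$ until:
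\begin{itemize}
\item $t(s)=\tr(\omega_0(s)P_\La)$ is non-zero, which is possible by \S1.1 applied to $\q^s$, and equals $\tr\omega_0(s)$ if $\q_s=0$;
\item $(\fk_*,\La)$ and $(\fk_*,p^{-a}\La)$ are frames;
\item $\ad\fk_*$ maps $\fk_*$ and $\La$ into $p^{a+5}$ times themselves.
\end{itemize}
If the support of $h$ is small, $h$ comes from a function $f$ supported in $\fk_{*,s}$. Let $\fk=p^k\fk_*$, with $k\ge a$ so large that $f$ is invariant under $\fk_s$. Form $\fj$, $J$, $K$, $e$ from the frame $(\fk,\La)$.

Let $Y_0\in\fk_{*,s}$ and $m_0=s\exp Y_0$. Consider the map
\[
(u,Y)\longmapsto\exp(u)\,s\exp(Y)\,\exp(-u),\qquad
u\in(s-1)^{-1}\fj^s,\quad Y\in Y_0+\fj_s .
\]
Multiply its value on the left by $m_0^{-1}$ and take the logarithm. The result is $(s^{-1}-1)u+(Y-Y_0)$ plus a contraction, because $[Y_0,p^{-a}\fj]$ and $[p^{-a}\fj,p^{-a}\fj]$ lie in $p^5\fj$. So the map is a bijection onto $m_0J$ preserving probability measures.

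The character $\theta_X$ extends to an $m_0$-invariant character of $\exp(p^{-a}\fj)$. It also extends to $\exp(\fk_*\oplus c\La)$. Hence $\theta_X(m_0^{-1}\,\cdot\,)$ pulls back to $\psi(\langle X,Y-Y_0\rangle)$.

It follows that $\delta_{m_0}e$ has the same orbital integrals as the image, under $Y\mapsto s\exp Y$, of the probability measure of $Y_0+\fj_s$ multiplied by $\psi(\langle X,Y_0-Y\rangle)$. In the same way $\delta_{m_0}e_K$ corresponds in $M$ to the probability measure of $Y_0+\fk_s$.

Apply (\ref{words}) with a good frame contained in $(\fk,\La)$. It sends $\delta_{m_0}e$ to $\delta_{m_0}e_K\otimes\omega(m_0)P_\La$. The second factor has trace $\chi(s)\psi(\langle X,Y_0\rangle)t(s)$. So, by (A), $\delta_{m_0}e$ has the orbital integrals of this multiple of $(\delta_{m_0}e_K)^G$. Sum over $Y_0$ with coefficients $\bar f(Y_0)$, take complex conjugates, and use (B) and Lemma \ref{lie}. This gives the formula, with
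\[
b(s)=b_{\La_s}\,|\det(1-s\mid\q^s)|^{-1/2}\big/\,\overline{t(s)} .
\]
If $s$ is regular then $\q_s=0$, and Lemma \ref{weil} gives the last assertion.
\end{proof}

In particular $R_x$ maps any given element of $\cC(M)$ into $\cC(G)$ for $x$ large.

\begin{Corollary}\label{regular}
\begin{enumerate}
\item Let $h\in\cC(M)$, and let $\gamma\in G$ be strongly regular and elliptic. For $x$ large, depending on $\gamma$,
\[
(R_xh)(\gamma)=b_M\sum_\delta\chi(\delta)\,\Xi(\delta)\,h(\delta),
\]
where $\delta$ runs over the $M$-classes conjugate to $\gamma$.
\item Let $h\in\cC(\m)$, and let $Y\in\g$ be regular and elliptic. For $X$ large, depending on $Y$,
\[
(\Ind_Xh)(Y)=\sum_{Y'}b_{Y'}\,\psi(\langle X,Y'\rangle)\,h(Y'),
\]
where $Y'$ runs over the $M$-classes conjugate to $Y$. The $b_{Y'}$ are non-zero and independent of $X$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) Decompose $h$ by (B). Take the supports so small that the terms whose centre is not conjugate to $\gamma$ vanish near the class of $\gamma$. By (\ref{local}) their images under $R_x$ vanish at $\gamma$. For the other terms $G_s$ is a torus, and $\Ind_X$ is multiplication by $\psi(\langle X,\cdot\,\rangle)$.

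(ii) Replace $Y$ by $t^2Y$, $X$ by $t^{-2}X$ and $h$ by $h(t^{-2}\,\cdot\,)$, for a fixed small $t\in F^\times$. This changes the left side by a constant and preserves the class of $X$. Then apply Proposition \ref{localform} with $s=1$, followed by (i).
\end{proof}

\subsection{Oscillating families}

The bound on $x$ in Corollary \ref{regular} is not uniform in $\gamma$. We now show that identities deduced from it nevertheless hold uniformly.

Keep $(G,M,\nu)$ and the class fixed. Let $G'$ be an inner form of $G$ or an endoscopic group, and let $s\in G'$ be elliptic. A \emph{branch at $s$} is a datum $(G'_s,M',\nu')$ with values in the same torus $D$, such that $\nu'$ sends every coroot to one of the cocharacters $\nu\circ\alpha^\vee$. Our pairs $x$ and families $c_r$ serve for every branch.

\begin{Definition}
A family $\phi_x\in\cC(G')$, defined for $x$ large, is \emph{oscillating} if the following holds for every elliptic $s$. There are finitely many branches $(M_i,\nu_i)$ at $s$, elements $h_i\in\cC(\m_i)$, and an open and closed invariant neighbourhood $U$ of $0$ in $\g'_s$, all independent of $x$, such that for $x$ large
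\begin{equation}\label{osc}
\phi_x(s\exp Y)=\sum_i\chi(\nu_i(s))\,(\Ind_Xh_i)(Y),\qquad Y\in U .
\end{equation}
\end{Definition}

For $h\in\cC(M)$ the family $R_xh$ is oscillating. To see this at $s$, decompose $h$ by (B) so finely that the terms whose centre is not $G$-conjugate to $s$ vanish near the class of $s$. Their images do so too, by (\ref{local}). Proposition \ref{localform} gives the form (\ref{osc}) for the other terms.

\begin{Lemma}\label{preserve}
If $\phi_x$ is an oscillating family on $H$, then $\cT\phi_x$ is oscillating.
\end{Lemma}

\begin{proof}
By (D) it is enough to treat $\chi(\nu'(s'))\,\cT(\Ind_Xh)$. Here $s'\in H$ corresponds to $s$, $(M',\nu')$ is a branch at $s'$, and $\cT$ is the operator for $(\h_{s'},\g_s)$. By (C), $\cT\Ind_Xh$ is a constant multiple of $\cF^{-1}\cT A_X\cF h$.

Write $X'$ for $X$ viewed in $\m'$. Let $Z'$ lie in the support of $\cF h$, and let $X'+Z'$ be related to an element of $\g_s$. The admissible isomorphism between their centralizers carries $\nu'$ to a homomorphism $\nu''$. This defines a branch $(M'',\nu'')$ at $s$, with $\nu''(s)=\nu'(s')$. The element of $\g_s$ is then $X''+Z''$, where $Z''\in\m''$ is related to $Z'$. Finitely many branches occur up to conjugacy, and they do not depend on $X$.

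Consider the product formula in (D) for $\Delta(X'+Z',X''+Z'')$. A root of $M''$ contributes a factor depending only on $\alpha(Z'')$. For an outer root and $X$ large, $\alpha(X''+Z'')$ equals $\alpha(X''^{\,0})$ times a square in $F_{\pm\alpha}$, because $Z''$ is bounded. So the transfer factor is unchanged if we replace $X$ by $X^0$ and multiply $Z'$ and $Z''$ by a small square. By descent at $X^0$, it is a constant, independent of $X$, times the transfer factor of $(\m',\m'')$.

Hence $\cT A_X\cF h=\sum_{M''}b_{M''}A_X\cT_{M''}\cF h$, where $\cT_{M''}$ is the operator for $(\m',\m'')$. So $\cT\Ind_Xh$ is a fixed linear combination of the functions $\Ind_X(\cF^{-1}\cT_{M''}\cF h)$.
\end{proof}

\begin{Lemma}\label{unique}
Let $\phi_x$ be oscillating. Suppose that, for each $\gamma$, we have $\phi_x(\gamma)=0$ for $x$ large depending on $\gamma$. Then $\phi_x=0$ for $x$ large.
\end{Lemma}

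\begin{proof}
There are finitely many conjugacy classes of compact maximal tori. By compactness it is enough to prove vanishing near each $s$. In (\ref{osc}), merge the branches that are conjugate under $G'_s$. Shrink $U$ so that $d\nu_i(U\cap\m_i)\subset\fd_0$.

Let $Y\in U$ be regular and elliptic, with centralizer $T$. By Corollary \ref{regular}(ii), for $x$ large depending on $Y$,
\[
0=\sum_i\sum_{Y'}b_{i,Y'}\,h_i(Y')\,\chi\big(\nu_i(s\exp Y')\big).
\]
Each pair $(i,Y')$ gives a homomorphism $T\to D$, by conjugating $Y$ to $Y'$ and applying $\nu_i$. This homomorphism determines the branch up to conjugacy. It also determines the $M_i$-class of $Y'$, since the stabilizer of $(M_i,\nu_i)$ in $G'_s$ centralizes $X$ and so equals $M_i$. The homomorphisms are therefore distinct. For a dense set of $Y$, so are the elements $\nu_i(s\exp Y')$ of $D(F)$.

Now let $\chi_1$ be any character of $D(F)$, given on $\exp\fd_0$ by $X_1$. For $x$ large, $X+X_1$ has the same class and size as $X$. So in the relation above we may multiply $\chi$ by the members of any fixed finite set of characters. Linear independence gives $h_i(Y')=0$. By density, $h_i$ vanishes on $U\cap\m_i$. By (\ref{local}), the right side of (\ref{osc}) vanishes on all of $U$ for $x$ large.
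\end{proof}

\subsection{The transfer theorem}\label{square}

Let $G$ and $M$ be quasi-split. For a maximal torus $T$, a set of $\chi$-data defines an embedding $j_T^G:{}^LT\to{}^LG$ \cite[\S2.6]{LS1}. We use Kaletha's extension of this construction \cite[\S6]{Ka2}. The characters $\zeta_r$ define an $L$-embedding $j_M:{}^LM\to{}^LG$ with the following property. For every maximal torus $T\subset M$ and any $\chi$-data for $M$, completed by the $\zeta_\alpha$ on the outer roots,
\begin{equation}\label{transitive}
j_M\circ j_T^M\ \text{ is conjugate to }\ j_T^G .
\end{equation}
The group $\wh M$ is the centralizer in $\wh G$ of the image of $\wh D$. The image of $j_M$ consists of the elements of ${}^LG$ that act on the image of $\wh D$ as their projection to $W_F$ does.

Let $(H,\kappa,\xi)$ be an endoscopic triple for $G$, with $\xi:{}^LH\to{}^LG$ and $\kappa\in\xi(Z(\wh H)^\Gamma)$. Let $(H,M',\nu')$ be a datum with values in $D$ and with $M'$ quasi-split. Suppose that $\xi\circ j_{M'}$ and $j_M$ agree on $\wh D$. Then $\xi\circ j_{M'}=j_M\circ\xi_M$ for a unique $\xi_M$, and $(M',\kappa,\xi_M)$ is an endoscopic triple for $M$.

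Choose transfer factors $\Delta_G$ and $\Delta_M$ of absolute value $1$. Extend them to the pure inner forms $G_z$ and $M_y$ in the usual way, by pairing $\kappa$ with the invariant in $H^1(F,T)$ of a stable conjugacy. We write $\Xi_G$ and $\Xi_H$ for the functions $\Xi$ of the two data.

\begin{Lemma}\label{factors}
There is a constant $\lambda_0$, of absolute value $1$, such that
\[
\Delta_G(\gamma',\delta)\,\Xi_H(\gamma')=\lambda_0\,\Delta_M(\gamma',\delta)\,\Xi_G(\delta)
\]
for every $y\in H^1(F,M)$ and all related $\gamma'\in M'$, $\delta\in M_y$ that are strongly $G$-regular.
\end{Lemma}

\begin{proof}
Both sides change in the same way under stable conjugacy of $\delta$, so we take $y=1$. Fix a pair of related maximal tori, and use $\chi$-data as in (\ref{transitive}). The terms $\Delta_I$ and $\Delta_{III_1}$ are constant on these tori. The two terms $\Delta_{III_2}$ are the same character, by (\ref{transitive}) for $G$ and $H$ and the definition of $\xi_M$. The quotient of the terms $\Delta_{II}$ is a constant times $\prod\zeta_\alpha(\alpha(\delta)-1)$, over the orbits of outer roots not from $H$. This product is $\Xi_G(\delta)/\Xi_H(\gamma')$. So the formula holds with a constant depending on the tori.

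Choose $t$ in the centre of $M$ with $\det(t-1\mid\q)\ne0$, and let $t'$ be its image in $M'$. Then $G_t=M$ and $H_{t'}=M'$. Every pair of related tori contains $(t',t)$. Near this point $\Xi_G$ and $\Xi_H$ are constant, and so is $\Delta_G/\Delta_M$ by (D). The constant is therefore independent of the tori.
\end{proof}

\begin{Theorem}\label{main}
There is a constant $\lambda$, of absolute value $1$, with the following property. For every $h\in\cC(M')$, for $x$ large, and for every $z\in H^1(F,G)$,
\[
\cT_H^{G_z}(R_xh)=\lambda\sum_{y\mapsto z}e(G_z)\,e(M_y)\;R_x\big(\cT_{M'}^{M_y}h\big).
\]
The sum is over the classes $y\in H^1(F,M)$ with image $z$.
\end{Theorem}

\begin{proof}
Both sides are oscillating families, the left one by Lemma \ref{preserve}. By Lemma \ref{unique} we may compare them at a fixed $\gamma\in G_z$, with centralizer $T$, for $x$ as large as we please. By Corollary \ref{regular}, the left side multiplied by $|H^1(F,T)|$ is
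\[
b_{M'}\sum_{\gamma'}\Delta_G(\gamma',\gamma)\,\Xi_H(\gamma')\,\chi(\gamma')\,h(\gamma'),
\]
where $\gamma'$ runs over conjugacy classes in $M'$. By the same corollary and Lemma \ref{weil}, the right side multiplied by $|H^1(F,T)|$ is
\[
\lambda\,b_M\sum_{(y,\delta)}\sum_{\gamma'}\Delta_M(\gamma',\delta)\,\Xi_G(\delta)\,\chi(\delta)\,h(\gamma').
\]
Here $\delta$ runs over the classes in $M_y$ such that $(y,\delta)$ maps to $(z,\gamma)$.

Let $\gamma'$ be related to $\gamma$. It determines a stable class in the pure inner forms of $M$. The rational classes in it form a torsor under $H^1(F,T)$. So do those in the stable class of $\gamma$ in the pure inner forms of $G$. Hence exactly one $(y,\delta)$ in the sum is related to $\gamma'$. For this pair $\nu(\delta)=\nu'(\gamma')$. Lemma \ref{factors} now gives equality term by term, with $\lambda=\lambda_0b_{M'}/b_M$.
\end{proof}

\section{Application to packets and to reducibility}

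\subsection{Packets}

Let $G$ be quasi-split with compact centre. Let $\varphi:W_F\times\mathrm{SL}_2(\mathbb C)\to{}^LG$ be a discrete parameter, so that its centralizer $S_\varphi$ in $\wh G$ is finite. Formal degrees are now taken for the measure of \cite{HII}, as corrected. It is the absolute value of an invariant form of top degree which, over $\bar F$, has value $1$ on a Chevalley basis. The next definition is recursive in $\dim G$.

\begin{Definition}\label{defpacket}
A \emph{packet for $\varphi$} is an injective map $\rho\mapsto\pi_\rho$ from $\mathrm{Irr}(S_\varphi)$ to the discrete series of the pure inner forms of $G$. The form $G_z$ carrying $\pi_\rho$ must correspond, under Kottwitz's isomorphism, to the character by which $Z(\wh G)^\Gamma$ acts on $\rho$. Put $\Theta^\kappa=\sum_\rho e(G_z)\tr\rho(\kappa)\,\Theta_{\pi_\rho}$. We require the following.
\begin{enumerate}
\item The connected centre of $G$ acts on $\pi_\rho$ by the character that $\varphi$ determines.
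\item $\Theta^1$ is constant on stable classes, across all pure inner forms.
\item Let $(H,\kappa,\xi)$ be an endoscopic triple with $\dim H<\dim G$, and let $\varphi=\xi\circ\varphi_H$. Then $\varphi_H$ has a packet such that
\[
\sum_{\gamma'\ \mathrm{stable}}\Delta(\gamma',\gamma)\,\Theta^1_H(\gamma')=\lambda\,\Theta^\kappa(\gamma)
\]
on all pure inner forms, for one constant $\lambda$ of absolute value $1$.
\item The formal degree of $\pi_\rho$ is $\dim\rho\cdot|S_\varphi|^{-1}\,|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)|$.
\end{enumerate}
\end{Definition}

We call the left side in (iii) the \emph{lift} of $\Theta^1_H$. The identities are imposed on the elliptic set. By \cite[Theorems 6.1 and 6.2]{A} they then hold on all strongly regular elements.

Twisting $\varphi$ by a cocycle in $Z(\wh G)$, and a packet by the corresponding character, gives a packet. Twisting $\xi$ by a cocycle in $Z(\wh H)$ multiplies $\Delta$ by the corresponding character. So (iii) need only be checked for one $\xi$ with a given image.

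\begin{Remark}
Suppose that $G_{\rm der}$ is simply connected. Then two packets with a common member have the same members. Indeed, summing over a stable class kills $\Theta^\kappa$ for $\kappa\ne1$. By orthogonality on $S_\varphi$, any one $\Theta_{\pi_\rho}$ therefore determines $\Theta^1$ up to a scalar.
\end{Remark}

\begin{Lemma}\label{realize}
Let $D$ be a torus. Let $\wh D\to\wh G$ be a homomorphism which is equivariant when $W_F\times\mathrm{SL}_2(\mathbb C)$ acts on $\wh G$ through $\varphi$. Then it comes from a datum $(G,M,\nu)$ with $M$ quasi-split, and $\varphi$ factors through $j_M$.
\end{Lemma}

\begin{proof}
The centralizer $\wh M$ of the image, with the outer action given by $\varphi$, is dual to a quasi-split group $M$ with a map to $D$. Let $T$ be a maximal torus of $M$. The conjugacy class of $\wh T\to\wh G$ is $\Gamma$-stable, so $T$ embeds in $G$ \cite[Corollary 2.2]{Ko}. With the roots of $M$ it generates an inner form of $M$ in $G$. A stable conjugate of this subgroup is quasi-split \cite[Lemma 3.3]{Ko}. The last assertion follows from the description of the image of $j_M$.
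\end{proof}

\begin{Theorem}\label{packets}
Let $(G,M,\nu)$ be a datum with $M$ quasi-split and of compact centre. Let $\rho\mapsto\tau_\rho$ be a packet for a discrete parameter $\varphi_M$ of $M$. Let $\varphi_\chi$ be the parameter of $\chi$, and put $\varphi=j_M\circ(\varphi_M\varphi_\chi)$. For $x$ large we have $S_\varphi=S_{\varphi_M}$, and $\rho\mapsto R_x\tau_\rho$ is a packet for $\varphi$.
\end{Theorem}

\begin{proof}
We use induction on $\dim G$.

\emph{The centralizer.} Let $E/F$ be a finite Galois extension splitting $G$, $M$ and $D$. For $\mu\in X_*(D)$, the character $\mu\circ\varphi_\chi$ of $W_E$ corresponds to a character of $E^\times$. On a fixed neighbourhood of $1$ it is
\begin{equation}\label{cft}
\exp t\longmapsto\psi\big(\mathrm{Tr}_{E/F}(X(d\mu)\,t)\big).
\end{equation}
Fix an open subgroup $I$ of the inertia group of $E$ on which $j_M\circ\varphi_M$ is trivial. On $I$, the parameter $\varphi$ is $\varphi_\chi$. For $x$ large, (\ref{cft}) shows that the connected centralizer of $\varphi(I)$ is $\wh M$. An element of the Weyl group fixing $\varphi(I)$ moves $X$ by a bounded amount. As in Lemma \ref{estimates}, it lies in the Weyl group of $M$. Hence $S_\varphi\subset\wh M$ and $S_\varphi=S_{\varphi_M}$.

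\emph{Injectivity.} The map $R_x$ is injective on each $M_y$. Suppose that representations of $M_y$ and $M_{y'}$ have the same image. By (\ref{close}) and Lemma \ref{estimates}(ii), the two copies of $X$ in $\g_z$ are conjugate under $G_z$. This means $y=y'$. The condition on $Z(\wh G)^\Gamma$ is the functoriality of Kottwitz's isomorphism.

\emph{Condition} (i). The centre of $G$ acts on $R_x\tau$ through $\tau\otimes\chi$. By (\ref{transitive}), $j_M$ is compatible with the projections to the $L$-group of the connected centre of $G$, because the embeddings $j_T$ are.

\emph{Condition} (ii). Let $h$ be the restriction of $\Theta_M^1$ to the quasi-split form. An elliptic stable class in $M$ with torus $T$ contains $|H^1(F,T)|/|H^1(F,M)|$ rational classes. So for the trivial triple $\cT h=|H^1(F,M)|^{-1}\Theta^1_M$. Theorem \ref{main} with $H=G$ gives
\begin{equation}\label{stable}
\cT_G^{G_z}(R_xh)=\lambda\,|H^1(F,M)|^{-1}\,\Theta^1_G .
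\end{equation}
The left side depends only on the stable class.

\emph{Condition} (iii). Let $\varphi=\xi\circ\varphi_H$. Then $\kappa\in S_{\varphi_M}$, so $\wh D$ maps into $\wh H$. The image of $\xi$ is $\wh H\cdot j_M\varphi_M(W_F)$, which does not depend on $x$. We may therefore take the triple from a finite list independent of $x$.

Lemma \ref{realize}, applied to $H$, puts us in the situation of \S\ref{square}. We have $\varphi_H=j_{M'}\circ(\varphi_{M'}\varphi_\chi)$, where $\varphi_M=\xi_M\circ\varphi_{M'}$. The parameter $\varphi_{M'}$ has a packet whose stable character lifts to $\Theta^\kappa_M$, up to a scalar of absolute value $1$. This holds by hypothesis, or by twisting if $\kappa$ is central in $\wh M$. By induction, its image under $R_x$ is a packet for $\varphi_H$.

Let $h$ be the restriction of $\Theta^1_{M'}$ to $M'$. By definition, $\cT_H^{G_z}\phi$ is the lift of $\cT_H^H\phi$ for any $\phi$. So by (\ref{stable}) for $H$, the function $|H^1(F,M')|\,\cT_H^{G_z}(R_xh)$ is the lift of $\Theta_H^1$. By Theorem \ref{main} it is also $\Theta_G^\kappa$. Both statements hold up to scalars of absolute value $1$ independent of $z$.

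\emph{Condition} (iv). The self-dual measure on $\q$ is $\prod|X_\alpha|^{1/2}$ times the Chevalley measure, the product being over all outer roots. By \S1.2, $R_x$ multiplies formal degrees by this product.

On the dual side $\wh\g=\wh\m\oplus\wh\q$, and $\varphi_\chi$ acts trivially on $\wh\m$. The space $\wh\q$ has no inertia invariants, so $|\gamma(0,\wh\q,\psi)|=q^{a/2}$, where $a$ is its Artin conductor. Let $e_E$ and $d_E$ be the ramification index and the differential exponent of $E/F$. By (\ref{cft}), the character of $E^\times$ attached to an outer coroot has conductor $-e_Ev(X_\alpha)-d_E$. For large $u$, the upper ramification group of $F$ of index $u$ is that of $E$ of index $e_E(u+1)-d_E-1$. So the root line has slope $u$ with $u+1=-v(X_\alpha)$. Thus $a=-\sum v(X_\alpha)$ and $q^{a/2}=\prod|X_\alpha|^{1/2}$.
\end{proof}

\subsection{Conclusion}

We need the analogue of Proposition \ref{exhaustion} for parameters.

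\begin{Lemma}\label{galois}
Attach an integer $N(M,\varphi_M)$ to every quasi-split twisted Levi subgroup $M$ with compact centre and every discrete parameter $\varphi_M$ of $M$. There is a finite set of pairs $(M,\varphi_M)$ such that every discrete parameter of $G$ is conjugate to some $j_M\circ(\varphi_M\varphi_\chi)$, with $(M,\varphi_M)$ in this set and $\sz(X)\ge N(M,\varphi_M)$.
\end{Lemma}

\begin{proof}
A discrete parameter has finite image on $W_F$, in the finite form of ${}^LG$. By Jordan's theorem this image has an abelian subgroup of bounded index, and hence a subgroup of bounded index in a maximal torus $\wh T$. The field $F$ has finitely many extensions of each degree. So there is one Galois extension $E$, splitting $G$, such that every $\varphi$ maps $W_E$ into $\wh T$ after conjugation.

Let $a_\alpha$ be the conductor of the character $\alpha^\vee\circ\varphi$ of $E^\times$. Given an increasing function $N'$, the pigeonhole principle gives $n$, bounded in terms of $N'$, such that no $a_\alpha$ lies in $(n,N'(n)]$. Raising a character to a fixed power lowers its conductor by a bounded amount. So if $N'(n)-n$ is large, the coroots with $a_\alpha\le n$ are the roots of a Levi subgroup $\wh M$.

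This subgroup is the connected centralizer of the image of the $n$th unit group of $E$. It is therefore normalized by $\varphi(W_F)$ and contains $\varphi(\mathrm{SL}_2(\mathbb C))$. Lemma \ref{realize}, with $\wh D=Z(\wh M)^\circ$, gives $\varphi=j_M\circ\varphi_1$ for one of finitely many $M$.

The parameter $\varphi_1$ determines a character of the connected centre of $M$, which is isogenous to $D$. On a fixed neighbourhood of $1$ this character is given by some $X\in\fd^*$. Choose $\chi$ for this $X$ and put $\varphi_M=\varphi_1\varphi_\chi^{-1}$. On $W_E$, the composites of $\varphi_M$ with the roots and with the characters of $\wh M$ have conductor at most $n+O(1)$. These span a subgroup of finite index in $X^*(\wh T)$. So the ramification of $\varphi_M$ is bounded in terms of $n$.

Discrete parameters of bounded ramification are finite in number up to conjugacy. For outer roots, $a_\alpha>N'(n)$ forces $\sz(X)\ge(N'(n)-O(1))/e_E$. It remains to choose $N'$ large enough.
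\end{proof}

\begin{Corollary}\label{finite}
Let $G$ be quasi-split with compact centre over any finite extension of $\mathbb Q_p$.
\begin{enumerate}
\item There are finitely many discrete parameters of twisted Levi subgroups of $G$ such that, if these have packets, every discrete parameter of $G$ has a packet.
\item There are finitely many discrete series representations of pure inner forms of such subgroups such that, if these lie in packets, every discrete series representation of every pure inner form of $G$ lies in a packet.
\end{enumerate}
In both statements $G$ counts as one of its twisted Levi subgroups.
\end{Corollary}

\begin{proof}
For (i), apply Lemma \ref{galois} to the bounds given by Theorem \ref{packets}. For (ii), note that every twisted Levi subgroup of $G_z$ is some $M_y$, with $M\subset G$ quasi-split \cite{Ko}. If it has compact centre, it has finitely many discrete series representations of level at most $n$. Choose a packet for each of them that lies in one, and let $N(n)$ exceed the corresponding bounds of Theorem \ref{packets}. Then apply Proposition \ref{exhaustion}.
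\end{proof}

\subsection{Points of reducibility}

Let $G_0=\Sp(V)$. A twisted Levi subgroup with compact centre has the form
\[
M_0=\Sp(V_0)\times U(V_1)\times\dots\times U(V_k).
\]
For $i\ge1$, $V_i$ is a non-zero skew-Hermitian space for a quadratic extension $E_i/E_i^+$ of finite extensions of $F$. Put $E_0=F$, and let $\nu$ be the product of the determinants of the unitary factors.

Given $i$ and $m$, add $m$ hyperbolic planes over $E_i$ to $V_i$. This gives a datum $(G,M,\nu)$ with the same torus $D$ and the same rays. It also gives a maximal parabolic subgroup $P=LN$ of $G$, with
\[
L=\GL_{m[E_i:F]}(F)\times G_0,\qquad L\cap M=\GL_m(E_i)\times M_0 .
\]
Write $\q=\q^-\oplus\q^0\oplus\q^+$ accordingly, with $\q^+\subset\mathrm{Lie}\,N$. Define a character of $L\cap M$ by
\[
\varepsilon(l)=\prod_{r\bmod\Gamma}\zeta_r\big(\det(l\mid\q_r^+)\big).
\]
It takes the place of the signature character of \cite{Bl}. On $M_0$ it equals $\varepsilon_0\circ\nu$ for a unique character $\varepsilon_0$ of $D(F)$. Let $\mu_{i,m}$ be the restriction of $\varepsilon\cdot(\varepsilon_0\circ\nu)^{-1}$ to $\GL_m(E_i)$.

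We also write $R_x$ for the maps attached to $L\cap M\subset L$ and to its two factors. For $i=0$, the map on the first factor is the identity.

The set $\Red$ is defined for unitary groups as in the introduction, with conjugate self-dual representations of the groups $\GL_m(E_i)$. We use M\oe glin's theorem \cite{M1,M2} in the following form. For a cuspidal representation, the sum of $m\lfloor s^2\rfloor$ over the pairs $(\pi,s)$ in $\Red$, with $\pi$ a representation of $\GL_m$, is $\dim V+1$ for $\Sp(V)$. It is $\dim_{E_i}V_i$ for $U(V_i)$.

\begin{Theorem}\label{red}
Let $\tau=\tau_0\otimes\dots\otimes\tau_k$ be an irreducible cuspidal representation of $M_0$. For $x$ large, $\sigma=R_x\tau$ is cuspidal and
\[
\Red(\sigma)=\coprod_{i=0}^k\big\{\big(R_x(\pi'\otimes\mu_{i,m}),\,s\big)\ :\ (\pi',s)\in\Red(\tau_i)\big\},
\]
where $\pi'$ is a representation of $\GL_m(E_i)$. Finitely many pairs $(M_0,\tau)$ account in this way for all cuspidal representations of $\Sp(V)$.
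\end{Theorem}

\begin{proof}
The operator $e\sigma(g)e$ vanishes outside $J^\sharp M_0J^\sharp$. For $g\in M_0$ it vanishes exactly when $e_K\tau(g)e_K$ does. So $R_x\tau$ is cuspidal exactly when $\tau$ is. The same holds for $\GL_m(E_i)$, whose centre is compact modulo $F^\times$. The last assertion now follows from Proposition \ref{exhaustion}.

\emph{Jacquet modules.} Let $a$ be central in $L$ and strictly contract $N$. Choose a special vertex of $M$ in an apartment for $L\cap M$. Let $w\in M$ fix it and represent the non-trivial element of $N_G(L)/L$. Choose a frame with $\fk$ a small Moy--Prasad lattice at this vertex, and with $\La$ stable under $w$ and graded by the weights of $a$. Its part of weight zero is a good frame for $L$, with idempotent $e_L$. The group $J$ has an Iwahori decomposition, and $\theta_X$ is trivial on its unipotent parts.

Let $\Pi=R_x\Pi'$, with $\Pi'$ irreducible. By Jacquet's lemma (see \cite[\S7]{BK}), $e_L\Pi_N$ is the quotient of $e\Pi$ by the nilspace of $e\delta_ae$. Moreover $e\delta_ge$ induces $e_L\delta_ge_L$, for $g\in L$ multiplied by a high power of $a$.

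On $e\Pi=\Pi'^K\otimes S^\La$ the operator $e\delta_ae$ is a tensor product, so this quotient is the tensor product of two quotients. The first is $(\Pi'_{N\cap M})^{K\cap L}$. For the second, write $S=C_c^\infty(\q^-)\otimes S_L$. The quotient map is evaluation at $0\in\q^-$. Through it, $l\in L\cap M$ acts by $|\det(l\mid\q^+)|^{1/2}$ times a Weil representation on $S_L$.

For symmetric $r$, the spaces $\q_r^+$ and $\q_r^-$ are conjugate dual. Hence $\Xi_G=\pm\,\varepsilon\,\Xi_L$ on $L\cap M$. By Lemma \ref{weil}, the Weil representation on $S_L$ is $\varepsilon$ times the one attached to $L$. For normalized Jacquet functors we obtain
\begin{equation}\label{jacquet}
e_L\,r_P(R_x\Pi')\simeq\big(\varepsilon\otimes r_{P\cap M}\Pi'\big)^{K\cap L}\otimes S_L^{\La\cap\q^0},
\end{equation}
as modules, through the isomorphism of Proposition \ref{hecke} for $L$.

\emph{Reducibility.} Let $(\pi',s)\in\Red(\tau_i)$. The representation of $M$ induced from $\pi'|\det|^s\otimes\tau$ is reducible. So it has an irreducible constituent whose Jacquet module is $\pi'|\det|^s\otimes\tau$. Let $\Pi'$ be the twist of this constituent by $(\varepsilon_0\circ\nu)^{-1}$. Put $\pi=R_x(\pi'\otimes\mu_{i,m})$, a unitary cuspidal representation.

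The formula for $\Psi$ shows that $R_x$ commutes with twisting by $|\det|^s$. By (\ref{jacquet}), $e_L\,r_P\Pi$ is the simple module attached to $\pi|\det|^s\otimes\sigma$. Hence $\Pi$ is a constituent of the representation induced from $\pi|\det|^s\otimes\sigma$.

If that induced representation were irreducible, $r_P\Pi$ would also contain the $w$-conjugate of $\pi|\det|^s\otimes\sigma$. Since $w$ fixes $e_L$, the module $e_L\,r_P\Pi$ would have length two. So the induced representation is reducible. This forces $\pi$ to be self-dual, and $(\pi,s)\in\Red(\sigma)$.

\emph{Counting.} For fixed $i$ and $m$ these pairs are distinct, because $R_x$ is injective. For different $i$ they are distinct by (\ref{close}), because the eigenvalues of $X$ on different $V_i$ are far apart. Their total contribution to M\oe glin's sum is
\[
\dim V_0+1+\sum_{i\ge1}[E_i:F]\dim_{E_i}V_i=\dim V+1 .
\]
So there are no other pairs.
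\end{proof}

\subsection{Examples}

If $M$ is a torus, every parameter of $M$ has a packet. Conditions (i) and (ii) of Definition \ref{defpacket} come from the correspondence for tori, (iii) is empty, and (iv) is in \cite{HII}. So the hypothesis of Theorem \ref{packets} holds for every compact maximal torus, however ramified.

In Theorem \ref{red}, take $V_0=0$ and every $V_i$ of dimension one. The set $\Red(\tau_0)$ consists of the trivial character of $F^\times$, with $s=1$. For $i\ge1$, $\Red(\tau_i)$ consists of the character $\tilde\tau_i(t)=\tau_i(t/\bar t)$ of $E_i^\times$, again with $s=1$.

For $i=0$ and $m=1$ we have $\q^+\simeq V$, on which $F^\times$ acts by scalars. Hence
\[
\mu_{0,1}=\prod_{i\ge1}\sgn_{E_i/E_i^+}\big|_{F^\times},\qquad
\Red(\sigma)=\{(\mu_{0,1},1)\}\cup\big\{\big(R_x(\tilde\tau_i\mu_{i,1}),1\big):i\ge1\big\}.
\]
Suppose that $p$ is odd, $k=1$ and $E_1/F$ is totally ramified. Then $\mu_{0,1}$ is a ramified quadratic character, in agreement with the last example of \cite{Bl}, and the formula says which of the two it is. For $p=2$ the same formula holds, and the character may be wildly ramified.

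\begin{thebibliography}{AFMO}\small
\bibitem[AFMO]{AFMO} J. Adler, J. Fintzen, M. Mishra and K. Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
\bibitem[A]{A} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem[Bl]{Bl} C. Blondel, \emph{Repr\'esentation de Weil et $\beta$-extensions}, Ann. Inst. Fourier 62 (2012).
\bibitem[BHS]{BHS} C. Blondel, G. Henniart and S. Stevens, \emph{Jordan blocks of cuspidal representations of symplectic groups}, Algebra Number Theory 12 (2018).
\bibitem[BHK]{BHK} C. Bushnell, G. Henniart and P. Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. 13 (2011).
\bibitem[BK]{BK} C. Bushnell and P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
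\bibitem[DR]{DR} S. DeBacker and M. Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. 169 (2009).
\bibitem[D]{D} M. Duflo, \emph{Construction de repr\'esentations unitaires d'un groupe de Lie}, in Harmonic analysis and group representations, Liguori, 1982.
\bibitem[FK]{FK} J. Fintzen and T. Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha and L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem[G]{G} W. T. Gan, \emph{A note on Kottwitz's invariant $e(G)$}, J. Algebra 208 (1998).
\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, and its \emph{Correction}, J. Amer. Math. Soc. 21 (2008).
\bibitem[H]{H} R. Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. 73 (1977).
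\bibitem[HM]{HM} R. Howe and A. Moy, \emph{Hecke algebra isomorphisms for $GL_n$ over a $p$-adic field}, J. Algebra 131 (1990).
\bibitem[Ka1]{Ka1} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).
\bibitem[Ka2]{Ka2} T. Kaletha, \emph{On $L$-embeddings and double covers of tori over local fields}, arXiv:1907.05173.
\bibitem[Kz1]{Kz1} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[Kz2]{Kz2} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).
\bibitem[Ko]{Ko} R. Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).
\bibitem[Ku]{Ku} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[LS1]{LS1} R. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
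\bibitem[LS2]{LS2} R. Langlands and D. Shelstad, \emph{Descent for transfer factors}, in The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem[M1]{M1} C. M\oe glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).
\bibitem[M2]{M2} C. M\oe glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Birkh\"auser, 2016.
\bibitem[N]{N} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[P1]{P1} \emph{Construction of supercuspidal representations}, arXiv:2612.48707.
\bibitem[P2]{P2} \emph{Types for reductive $p$-adic groups}, arXiv:2612.43284.
\bibitem[Ta]{Ta} G. K.-F. Tam, \emph{Endoscopic liftings and parameters of epipelagic representations for classical groups}, arXiv:2609.28189.
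\bibitem[Th]{Th} T. Thomas, \emph{Weil representation and transfer factor}, Algebra Number Theory 7 (2013).
\bibitem[W]{W} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}
\end{document}
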